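\documentclass{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\def\Z{{\mathcal Z}}
\def\HH{{\mathcal H}}
\def\g{{\mathfrak g}}
\def\m{{\mathfrak m}}
\def\p{{\mathfrak p}}
\def\q{{\mathfrak q}}
\def\uu{{\mathfrak u}}
\def\rr{{\mathfrak r}}
\def\que{{\mathbb Q}}
\def\real{{\mathbb R}}
\def\zed{{\mathbb Z}}
\def\pee{{\mathbb P}}
\def\eps{{\varepsilon}}
\def\hgt{\operatorname{ht}}
\def\ad{\operatorname{ad}}
\def\Lie{\operatorname{Lie}}
\def\sv{\sideset{}{^*}\sum_v}

\begin{document}

\title{Small points on flag varieties outside a union of varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be a number field, or a function field in one variable over an arbitrary field. We extend Cassels' theorem on small zeros of quadratic forms to all projective homogeneous varieties. In characteristic zero, if such a variety has a $K$-point, then it has one outside any given union of varieties not containing it, with height bounded by an explicit power of the height of its equations. The exponent is polynomial in the number of variables, and the bound does not involve the height of the varieties avoided. We deduce this from a bound for parabolic subalgebras of semisimple Lie algebras, which also holds in large positive characteristic. The proof is a descent that uses only Siegel's lemma, and it treats all types of groups at once.
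\end{abstract}

\maketitle

\section{Introduction and statement of results}

Cassels \cite{cassels} proved that an isotropic integral quadratic form $F$ in $N$ variables has a nontrivial zero of height $\ll H(F)^{(N-1)/2}$. His theorem was carried over to number fields by Raghavan \cite{raghavan}, and to function fields over an arbitrary field of constants by Prestel \cite{prestel} and Pfister \cite{pfister}. Schlickewei \cite{schlickewei} and Vaaler \cite{vaaler} treated totally isotropic subspaces, and Chan and Fukshansky \cite{CF} treated hermitian forms over quaternion algebras. Following work of Masser \cite{masser}, Chan, Fukshansky and Henshaw \cite{CFH} found small zeros outside an arbitrary union of varieties. Sharper bounds were later obtained by Gaudron and R\'emond \cite{GR2}. See \cite{survey} for an account of the subject.

Each of these results finds a small point on a projective variety that is homogeneous under a classical group. The proofs depend on the presence of a form, typically through the second point in which a line meets a quadric. The goal of this paper is to show that homogeneity alone is enough.

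Throughout, $K$ is either a number field or a finite extension of $k(t)$, where $k$ is any field. By a \emph{flag variety} in $\pee^{N-1}$, $N\ge2$, we mean a closed $K$-subvariety $X$ that lies in no hyperplane and becomes, over $\overline K$, an orbit of a connected subgroup of $\mathrm{GL}_N$. Examples are smooth quadrics, Grassmannians of isotropic subspaces, generalized Severi--Brauer varieties, and all twisted flag varieties of the exceptional groups. In characteristic zero, $X$ is cut out by the space $I_X$ of quadratic forms that vanish on it \cite{lichtenstein}.

As in \cite{CFH}, $\Z$ denotes a union of finitely many varieties, each defined by a finite set of forms over $K$, and $M$ is the sum of the largest degrees occurring in these sets. The heights $H$ and $\HH$ are recalled in Section~\ref{prelim}. We write $A\ll B$ for
\[
A\le e^{C(\sigma+\mu)}B,
\]
where $C$ is effective and depends only on $N$. Here $\sigma$, defined in \eqref{sigma}, measures the discriminant or the genus of $K$. We put $\mu=0$ if $K$ is a function field with infinite $k$, and $\mu=\log(M+2)$ otherwise.

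\begin{thm}\label{main}
Let $K$ have characteristic zero, and let $X\subseteq\pee^{N-1}$ be a flag variety with $X(K)\ne\emptyset$ and $X\not\subseteq\Z$. Then there exist linearly independent points $x_1,\dots,x_N\in X(K)\setminus\Z$ such that
\[
H(x_i)\ll \HH(I_X)^{N^{11}}\qquad(1\le i\le N).
\]
\end{thm}

Behind this lies a statement in which the quadratic space $(V,F)$ of \cite{vaaler,CFH} is replaced by a Lie algebra, and totally isotropic subspaces are replaced by parabolic subalgebras. Let $F\colon K^N\times K^N\to K^N$ be a bilinear map, and let $V\subseteq K^N$ be a nonzero $L$-dimensional subspace with $F(V,V)\subseteq V$. Put
\[
\HH(V,F)=H(F)^L\,\HH(V).
\]

\begin{thm}\label{lie}
Suppose that $(V,F)$ is the Lie algebra of a semisimple adjoint $K$-group $G$, and that the characteristic of $K$ is zero or greater than $2L$. Let $Q$ be a proper parabolic $K$-subgroup of $G$.
\begin{enumerate}
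\item[(i)] Some $G(K)$-conjugate $\q$ of $\Lie Q$ satisfies $\HH(\q)\ll\HH(V,F)^{L^4}$.
\item[(ii)] Embed the variety of conjugates of $\Lie Q$ by Pl\"ucker coordinates, and suppose that it is not contained in $\Z$. Then some $G(K)$-conjugate $\q$ of $\Lie Q$ lies outside $\Z$ and satisfies $\HH(\q)\ll\HH(V,F)^{L^6}$.
\item[(iii)] There is a grading $V=\bigoplus_{j\in\zed}V_j$ in which $\bigoplus_{j\ge0}V_j$ is the Lie algebra of a minimal parabolic $K$-subgroup, and $\HH(V_j)\ll\HH(V,F)^{L^5}$ for all $j$.
\end{enumerate}
\end{thm}

Part (iii) is an analogue of an effective Witt decomposition, with $V_0$ in the role of the anisotropic part. For $K=k(t)$ we have $\sigma=0$, and we obtain the following extension of Prestel's theorem.

\begin{cor}\label{degree}
Let $k$ be any field of characteristic zero. Let $X\subseteq\pee^{N-1}$ be a flag variety over $k(t)$, and let $I_X$ be spanned by forms $Q_1,\dots,Q_r$ with coefficients in $k[t]$. If $X$ has a $k(t)$-point, then the points whose coordinates are polynomials of degree at most
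\[
N^{11}(\deg_tQ_1+\dots+\deg_tQ_r)
\]
are Zariski dense in $X$.
\end{cor}

Thus solubility over $k(t)$ is expressed by an explicit existential sentence over $k$. In particular, for flag varieties given by such equations over $\que[t]$, solubility over $\real(t)$ and over $\que_p(t)$ is decidable. For arbitrary equations over $\real(t)$ this is false \cite{denef}.

We now compare these results with what is known beyond classical groups. For a fixed group over a global field, reduction theory (see \cite{harder} for function fields) bounds the smallest point uniformly in the adelic metric. This is the finiteness of Watanabe's fundamental Hermite constants \cite{watanabe}. Explicit upper bounds for flags of $\mathrm{GL}_n$ are given in \cite{meyer}. For principal bundles on curves over an algebraically closed field there is the Nagata-type theorem of Holla and Narasimhan \cite{HN}. Over $\que$, Li and Margulis \cite{LM} and Mohammadi, Salehi Golsefidy and Thilmany \cite{MST} used spectral gaps to make reduction theory polynomially effective; in the general setting of \cite{MST} the exponents are unspecified. We therefore do not present the mere existence of a polynomial bound over number fields as the new point. What the theorems above add is an explicit exponent, polynomial in the dimension and uniform in both the group and the field. This includes infinite fields of constants, where volumes and spectral gaps are not available.

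The results have two limitations. Small positive characteristic is excluded. Also, our exponents are surely not optimal, and for quadrics they are much larger than those of \cite{CFH,GR2}. Kneser's example in the addendum to \cite{cassels} shows only that the exponent in Theorem~\ref{main} must grow at least linearly with $N$.

The plan of taking a smallest solution and producing a smaller one by Diophantine approximation is due to Cassels. Working with one simple root at a time is standard in reduction theory, and we avoid $\Z$ by a small specialization, as in \cite{CFH}. The step that replaces Cassels' use of the form is as follows. A parabolic subalgebra is defined by a grading element $z$. Every lift of $z$ modulo the nilradical determines an opposite parabolic subalgebra, and Siegel's lemma supplies a lift for which that subalgebra is smaller. When the nilradical is not abelian, the lift has to be chosen in two stages.

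Section~\ref{prelim} sets up heights and Lie algebras. Section~\ref{rankone} carries out the descent for groups of relative rank one. Section~\ref{tech} passes to arbitrary rank and constructs grading elements in general position. The main results are proved in Section~\ref{proofs}. Appendix~\ref{app} contains the form of Siegel's lemma that we need over function fields.

\section{Preliminaries}\label{prelim}

\subsection{Notation}
If $K$ is a number field, let $d=[K:\que]$, let $\mathcal D_K$ be the discriminant, let $|\ |_v$ extend the usual absolute values of $\que$, and put $d_v=[K_v:\que_v]$. If $K$ is a function field, we may assume that $k$ is algebraically closed in $K$. We then let $d=[K:k(t)]$, let $g$ be the genus, and put $|a|_v=e^{-\operatorname{ord}_v(a)}$ and $d_v=\deg v$. In both cases we abbreviate $\sum_v(d_v/d)(\cdots)$ to $\sum^*_v(\cdots)$, so that $\sum^*_v\log|a|_v=0$ for $a\in K^\times$. Define
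\begin{equation}\label{sigma}
\sigma=\begin{cases}1+d^{-1}\log|\mathcal D_K|&\text{if $K$ is a number field,}\\ (g+d-1)/d&\text{if $K$ is a function field.}\end{cases}
\end{equation}
We write $A\preceq B$ if $A\le B+C\sigma$ with $C$ depending only on $N$. The symbol $c_v$ denotes constants $c_v\ge1$, equal to $1$ for almost all $v$, such that $\sum^*_v\log c_v\preceq0$. They may change from line to line. They account for archimedean triangle inequalities and for bounded denominators, and they all equal $1$ over function fields.

\subsection{Heights}
An \emph{adelic space} is a finite-dimensional $K$-space $W$ with a norm $\|\ \|_v$ on each $W\otimes K_v$, subject to three conditions. At archimedean places the norm is Euclidean or Hermitian. At the other places it is the maximum norm in some basis, which we call orthonormal. Finally, one $K$-basis is orthonormal for almost all $v$.

Subspaces, quotients and exterior powers of adelic spaces are adelic spaces. Over $K_v$, every element of a quotient has a lift of the same norm, which we call an \emph{isometric lift}. Every chain of subspaces has an adapted orthonormal basis. For $0\ne w\in W$ and a basis $w_1,\dots,w_n$ of $W$, put
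\[
\hgt(w)=\sv\log\|w\|_v,\qquad \hgt(W)=\hgt(w_1\wedge\dots\wedge w_n),
\]
with $\hgt(W)=0$ if $W=0$. Then $\hgt(W)=\hgt(W')+\hgt(W/W')$ for every subspace $W'$, and Hadamard's inequality gives $\hgt(W)\le\sum\hgt(w_i)$.

For a bijective linear map $A\colon W_1\to W_2$, or a perfect pairing $\kappa\colon W_1\times W_2\to K$, let $\|\det\ \|_v$ be the absolute value of its determinant in orthonormal bases. The product formula gives
\begin{equation}\label{det}
\begin{aligned}
\sv\log\|\det A\|_v&=\hgt(W_2)-\hgt(W_1),\\
\sv\log\|\det\kappa\|_v&=-\hgt(W_1)-\hgt(W_2).
\end{aligned}
\end{equation}

For the standard norms $\|\ \|^0_v$ on $K^N$, the exponentials of $\hgt(w)$ and $\hgt(W)$ are the usual heights $\HH(w)$ and $\HH(W)$, and both are at least $1$. Using the maximum norm at every place gives $H(w)\le\HH(w)$. We put $h(w)=\log H(1,w)$. Forms and bilinear maps are identified with their vectors of coefficients.

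\begin{lem}[Siegel's lemma]\label{siegel}
An adelic space $W$ of dimension $n$, $1\le n\le N$, has a basis with $\sum\hgt(w_i)\preceq\hgt(W)$. In particular, it contains $w\ne0$ with $n\hgt(w)\preceq\hgt(W)$.
\end{lem}

Over number fields this is the adelic second theorem of Minkowski, which gives $\sum\hgt(w_i)\le\hgt(W)+\frac n2\log\bigl(n|\mathcal D_K|^{1/d}\bigr)$; see \cite{BV,GR1}. The function field case is proved in Appendix~\ref{app}.

\subsection{Lie algebras}\label{liealg}
Let $(V,F)$ and $G$ be as in Theorem~\ref{lie}. Write $\g=V$ and $[x,y]=F(x,y)$, and note that $L\ge3$. We give $\g$ the norms $\|x\|_v=|F|_v\|x\|^0_v$, where $|F|_v$ is the largest absolute value of a coefficient of $F$. Then
\begin{equation}\label{bracket}
\|[x,y]\|_v\le c_v\|x\|_v\|y\|_v,
\end{equation}
and every subspace $W\subseteq\g$ satisfies
\begin{equation}\label{compare}
\hgt(W)=\log\HH(W)+\dim W\cdot\log H(F)\ge\log\HH(W)\ge0.
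\end{equation}
Put
\[
D=\hgt(\g)=\log\HH(V,F).
\]
All subquotients of $\g$ carry the induced norms. By taking isometric lifts, we see that \eqref{bracket} holds for every bilinear map between subquotients that is induced by the bracket. It also follows that $\|x\|_v\ge c_v^{-1}$ whenever $\ad x$ has the eigenvalue $1$.

Under our assumption on the characteristic, the Killing form $\kappa$ is nondegenerate and $G=\operatorname{Aut}(\g)^\circ$ \cite{seligman,steinberg}. If $\ad e$ is nilpotent, then $(\ad e)^L=0$, so $\exp(a\ad e)$ is a one-parameter family of automorphisms. Hence $\exp(\ad e)\in G(K)$.

We use the structure theory of \cite{BT}. Among the minimal parabolic $K$-subgroups of $G$, \emph{fix one, $P$, whose unipotent radical has Lie algebra of least height}. A minimum exists, by Northcott's theorem over number fields, and because heights are nonnegative elements of $d^{-1}\zed$ over function fields. Let $S\subseteq P$ be a maximal split torus, $\Delta$ the corresponding set of simple relative roots, and $\g_\beta$ the relative root spaces.

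For $\Theta\subseteq\Delta$ there is a cocharacter of $S$ that pairs to $1$ with the roots in $\Theta$ and to $0$ with the other simple roots. It defines a grading of $\g$, and its derivative $z_\Theta\in\g$ acts by $j$ in degree $j$. Let $\p_\Theta$, $\uu_\Theta$ and $\p_\Theta^-$ be the sums of the parts of degree $\ge0$, $>0$ and $\le0$, respectively. Thus $\p_\Delta=\Lie P$. We need three standard facts.

\begin{enumerate}
\item[(a)] The Lie algebra of any parabolic $K$-subgroup is $G(K)$-conjugate to some $\p_\Theta$, and also to some $\p^-_{\Theta'}$. The orbit of $\p_\Theta^-$ under the unipotent radical $U_\Theta$ of the group belonging to $\p_\Theta$ is dense in its conjugacy class.
\item[(b)] The $\g_\alpha$ with $\alpha\in\Delta$ generate $\uu_\Delta$. Consequently $\uu_\Theta$ is the ideal of $\uu_\Delta$ generated by the $\g_\alpha$ with $\alpha\in\Theta$. The degrees in each of our gradings form an interval $[-\ell,\ell]$ with $2\ell<L$, so they are distinct in $K$.
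\item[(c)] In a reductive group of semisimple $K$-rank one, any two distinct minimal parabolic $K$-subgroups are opposite. This follows from the relative Bruhat decomposition.
\end{enumerate}

Suppose that $s\equiv z_\Theta+e$ modulo degrees greater than $j$, where $e$ has degree $j\ge1$. Then $\exp(\ad e/j)s\equiv z_\Theta$ modulo the same degrees. By induction,
\begin{equation}\label{conj}
\text{every } s\in z_\Theta+\uu_\Theta \text{ equals } uz_\Theta \text{ for some $u\in G(K)$ preserving $\uu_\Theta$.}
\end{equation}

\begin{lem}\label{levi}
We have $0\preceq\hgt(\p_\Theta/\uu_\Theta)\preceq D$. If $\Theta\ne\emptyset$, the class $\bar z_\Theta$ of $z_\Theta$ in $\p_\Theta/\uu_\Theta$ satisfies $\hgt(\bar z_\Theta)\preceq2D$.
\end{lem}

\begin{proof}
We omit the subscript $\Theta$. By \eqref{bracket}, $|\kappa(x,y)|_v\le c_v\|x\|_v\|y\|_v$. The Killing form pairs $\p/\uu$ perfectly with itself, and $\uu$ perfectly with $\g/\p$. So \eqref{det} gives
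\[
\hgt(\p/\uu)\succeq0,\qquad\hgt(\uu)+\hgt(\g/\p)\succeq0.
\]
These two quantities add up to $D$, which proves the first claim.

Let $\g^j$ be the sum of the parts of degree at least $j$. For $x\in\p\otimes K_v$,
\[
\kappa(z,x)=\sum_jj\operatorname{tr}\bigl(\ad x\mid\g^j/\g^{j+1}\bigr),
\]
and this has absolute value at most $c_v\|x\|_v$. So the functional $\kappa(\bar z,\cdot)$ on $\p/\uu$ has norm at most $c_v$. Cramer's rule, applied to the matrix of $\kappa$ on $\p/\uu$ in an orthonormal basis, gives $\|\bar z\|_v\le c_v\|\det\kappa\|_v^{-1}$. By \eqref{det}, $\hgt(\bar z)\preceq2\hgt(\p/\uu)\preceq2D$.
\end{proof}

\section{Groups of rank one}\label{rankone}

Fix $\alpha\in\Delta$, put $\Delta'=\Delta\setminus\{\alpha\}$, and let
\[
\m=\p_{\Delta'}/\uu_{\Delta'}.
\]
This is isomorphic to the Lie algebra of the Levi subgroup $G_\alpha=Z_G((\ker\alpha)^\circ)$, which has semisimple $K$-rank one. The weights of $S$ on $\m$ lie among the $j\alpha$ with $|j|\le2$. Let $\m^j$ be the sum of the weight spaces for $i\alpha$ with $i\ge j$, and put $\m_j=\m^j/\m^{j+1}$. Then
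\[
\m^1=\uu_\Delta/\uu_{\Delta'},\qquad\m_0=\p_\Delta/\uu_\Delta.
\]
Write $m_j=\dim\m_j=m_{-j}$ and $a_j=\hgt(\m_j)$. Here $m_1>0$, while $m_2$ may be zero. Define $\nu$, $\tau$, $\eps_1$ and $\eps_2$ by
\begin{equation}\label{tau}
\nu=m_1+2m_2,\qquad 2\nu\tau=a_1+a_2-a_{-1}-a_{-2},\qquad a_j=jm_j\tau+\eps_j.
\end{equation}
Our task is to bound $\tau$ from above.

Let $z\in\m_0$ be the class of $z_{\{\alpha\}}$, and put $Z_v=\|z\|_v$ and $\zeta=\hgt(z)$. Any lift of $z$ to $\m^0\otimes K_v$ acts on $\m_1$ as the identity, so $Z_v\ge c_v^{-1}$. Since $\uu_{\{\alpha\}}\subseteq\uu_\Delta$, we also have $Z_v\le\|\bar z_{\{\alpha\}}\|_v$. Hence, by Lemma~\ref{levi},
\begin{equation}\label{zeta}
0\preceq\zeta\preceq2D.
\end{equation}

We first show that $\m_1$ and $\m_2$ contain no unusually short vectors.

\begin{lem}\label{noshort}
For $j=1,2$, every nonzero $e\in\m_j$ satisfies $\hgt(e)\succeq j\tau$. Moreover $0\preceq\eps_j\preceq D/2$.
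\end{lem}

\begin{proof}
Identify the graded Lie algebra $\bigoplus\m_i$ with $\Lie G_\alpha$. The element $u=\exp(\ad e)$ of $G(K)$ centralizes $(\ker\alpha)^\circ$, so it lies in $G_\alpha(K)$. It does not preserve the minimal parabolic subalgebra $\m_{\le0}$, because the component of $uz$ in degree $j$ is $-je$. By (c), the subalgebras $u\m_{\le0}$ and $\m_{\le0}$ are opposite, so $u\m_{<0}\cap\m_{\le0}=0$. Thus $u$ followed by projection is a bijection
\[
A\colon\m_{-1}\oplus\m_{-2}\longrightarrow\m_1\oplus\m_2,
\]
where both sums are taken to be orthogonal.

The block of $A$ from $\m_{-a}$ to $\m_b$ is $(\ad e)^n/n!$ with $n=(a+b)/j$, and it is zero if $n$ is not an integer. Its norm is at most $c_v\|e\|_v^{(a+b)/j}$. Every term in the expansion of $\det A$ is therefore at most $c_v\|e\|_v^{2\nu/j}$. Now \eqref{det} gives $2\nu\tau\preceq(2\nu/j)\hgt(e)$, which is the first claim.

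Together with Lemma~\ref{siegel}, this implies $a_j\succeq jm_j\tau$, that is, $\eps_j\succeq0$. Finally, by \eqref{tau} and Lemma~\ref{levi},
\[
2(\eps_1+\eps_2)=a_1+a_2+a_{-1}+a_{-2}=\hgt(\m)-a_0\preceq D.\qedhere
\]
\end{proof}

The next lemma is the only place where the minimality of $P$ is used.

\begin{lem}\label{opposite}
Let $s\in\m^0$ be a $K$-rational lift of $z$. Let $R_v\ge1$ be real numbers, almost all equal to $1$. Suppose that for every $v$ we can write
\[
s=x_0+x_1+x_2,\qquad x_i\in\m^i\otimes K_v,\qquad\|x_i\|_v\le c_vZ_vR_v^{\,i}.
\]
Then $r=\sum^*_v\log R_v$ satisfies $\tau\preceq r+2\zeta$.
\end{lem}

\begin{proof}
The argument for \eqref{conj} shows that $s$ is conjugate to $z_{\{\alpha\}}$ under $G_\alpha(K)$, by an element preserving $\m^0$. So the sum $\uu'$ of the eigenspaces of $\ad s$ on $\m$ for the eigenvalues $-1$ and $-2$ is the nilradical of a minimal parabolic subalgebra. Its preimage in $\p_{\Delta'}$ is the nilradical belonging to a minimal parabolic $K$-subgroup of $G$, and it has height $\hgt(\uu_{\Delta'})+\hgt(\uu')$. By the choice of $P$,
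\begin{equation}\label{minimal}
a_1+a_2\le\hgt(\uu').
\end{equation}

The projection $\Pi$ of $\m$ onto $\uu'$ with kernel $\m^0$ is a polynomial in $\ad s$ of degree at most $4$, with coefficients in $\frac1{24}\zed$. Fix $v$, substitute $s=x_0+x_1+x_2$, and collect the words according to the sum of their subscripts. Using $Z_v\ge c_v^{-1}$, we obtain
\[
\Pi=\sum_{i=0}^{8}\Pi_i,\qquad\Pi_i\m^j\subseteq\m^{j+i},\qquad\|\Pi_i\|_v\le c_vZ_v^4R_v^{\,i}.
\]
Put $m=m_1+m_2$. Choose unit vectors $y_1,\dots,y_m$ lifting an orthonormal basis of $(\m/\m^0)\otimes K_v$, with $m_1$ of them in $\m^{-1}$. The determinant of the map $\m/\m^0\to\uu'$ induced by $\Pi$ has size
\[
\|\Pi y_1\wedge\dots\wedge\Pi y_m\|_v=\Bigl\|\sum_{i_1,\dots,i_m}\Pi_{i_1}y_1\wedge\dots\wedge\Pi_{i_m}y_m\Bigr\|_v .
\]
The term indexed by $(i_1,\dots,i_m)$ lies in degrees at least $-\nu+i_1+\dots+i_m$ of $\bigwedge^m\m$. The largest degree occurring in $\bigwedge^m\m$ is $\nu$, so this term vanishes unless $i_1+\dots+i_m\le2\nu$. The determinant therefore has size at most $c_vZ_v^{4m}R_v^{2\nu}$. By \eqref{det},
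\[
\hgt(\uu')\preceq a_{-1}+a_{-2}+4m\zeta+2\nu r.
\]
Compare this with \eqref{minimal}, and use $m\le\nu$ and $\zeta\succeq0$.
\end{proof}

\begin{prop}\label{descent}
The space $\m_1$ has a basis of vectors $e$ with $\hgt(e)\preceq(2L^2-2)D$.
\end{prop}

\begin{proof}
We first prove that
\begin{equation}\label{taubound}
\tau\preceq\Bigl(\frac52+(m_1+1)\Bigl(3m_2+\frac94\Bigr)\Bigr)D,
\end{equation}
by constructing a small lift of $z$ in two stages.

\smallskip
\emph{First stage.} Let $W_1\subseteq\m^0/\m^2$ be the preimage of the line $Kz\subseteq\m_0$. It has dimension $m_1+1$ and height $\zeta+a_1$. Lemma~\ref{siegel} gives a nonzero $s_1\in W_1$ with
\begin{equation}\label{s1}
(m_1+1)\hgt(s_1)\preceq\zeta+m_1\tau+\eps_1.
\end{equation}
If $s_1\in\m_1$, then $\hgt(s_1)\succeq\tau$ by Lemma~\ref{noshort}. In that case $\tau\preceq\zeta+\eps_1\preceq\frac52D$, and \eqref{taubound} holds.

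Otherwise, scale $s_1$ so that it lifts $z$. Then $\|s_1\|_v\ge Z_v$ for all $v$. Define $r_1$ and $\tau_1$ by $\hgt(s_1)=\zeta+r_1$ and $\tau_1=\tau-r_1$. Inequality \eqref{s1} becomes
\begin{equation}\label{stage1}
\tau\preceq\zeta+\eps_1+(m_1+1)(\tau_1-\zeta).
\end{equation}

\smallskip
\emph{Second stage.} Let $W_2\subseteq\m^0$ be the preimage of $Ks_1$, and let $\lambda\colon W_2\to K$ be the linear form such that $w$ maps to $\lambda(w)s_1$. Put $T_v=\|s_1\|_v^2/Z_v$, so that $T_v\ge\|s_1\|_v$. We give $W_2$ the new norms
\[
\|w\|'_v=\begin{cases}\max\{\|w\|_v,\ T_v|\lambda(w)|_v\}&\text{if $v\nmid\infty$ or $K$ is a function field},\\ \bigl(\|w\|_v^2+T_v^2|\lambda(w)|_v^2\bigr)^{1/2}&\text{if $v$ is archimedean}.\end{cases}
\]
These make $W_2$ an adelic space, whose heights we denote by $\hgt'$. The norms on $\m^2=\m_2$ are unchanged, and the new quotient norm of $s_1$ is at most $c_vT_v$. Hence
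\[
\hgt'(W_2)\preceq a_2+\zeta+2r_1.
\]
Lemma~\ref{siegel} gives a nonzero $s\in W_2$ with
\begin{equation}\label{s2}
(m_2+1)\hgt'(s)\preceq2m_2\tau+\eps_2+\zeta+2r_1.
\end{equation}
We claim that
\begin{equation}\label{lower}
\hgt'(s)\succeq2\tau-3\zeta.
\end{equation}
If $s\in\m_2$, this follows from Lemma~\ref{noshort} and $\zeta\succeq0$. Otherwise, scale $s$ so that $\lambda(s)=1$, and put
\[
R_v=(\|s\|'_v/Z_v)^{1/2}\ge\|s_1\|_v/Z_v\ge1.
\]
Over $K_v$, let $x_0$ be an isometric lift of $z$ to $\m^0$, and let $y$ be an isometric lift of $s_1$ to $\m^0$. Put $x_1=y-x_0\in\m^1$ and $x_2=s-y\in\m^2$. We have $\|x_0\|_v=Z_v$, $\|y\|_v\le Z_vR_v$ and $\|s\|_v\le Z_vR_v^2$. So Lemma~\ref{opposite} applies, and
\[
\hgt'(s)=\zeta+2r\succeq\zeta+2(\tau-2\zeta).
\]
This proves \eqref{lower}.

Substituting \eqref{lower} into \eqref{s2} gives $2\tau_1\preceq\eps_2+(3m_2+4)\zeta$. By \eqref{zeta} and Lemma~\ref{noshort},
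\[
\tau_1-\zeta\preceq\tfrac12\eps_2+\tfrac12(3m_2+2)\zeta\preceq\bigl(3m_2+\tfrac94\bigr)D.
\]
Together with \eqref{stage1}, this proves \eqref{taubound}.

\smallskip
By Lemma~\ref{siegel}, $\m_1$ has a basis whose heights add up to a quantity $\preceq m_1\tau+\eps_1$. Each of these heights is $\succeq\tau$, so each is $\preceq\tau+\eps_1$. Since $2(m_1+m_2)+1\le L$ and $L\ge3$,
\[
(m_1+1)(m_2+1)\le(L+3)^2/16\le L^2/4.
\]
Hence $\tau+\eps_1\preceq(3+\frac34L^2)D\le(2L^2-2)D$.
\end{proof}

\section{Technical lemmas}\label{tech}

We now combine the information coming from the different simple roots.

\begin{lem}\label{nilradical}
For every $\Theta\subseteq\Delta$, we have $\hgt(\uu_\Theta)\preceq L^4D/4$.
\end{lem}

\begin{proof}
Let $\uu^j$ be the part of degree at least $j$ in the grading defined by $z_\Delta$, and put
\[
A^j_\Theta=(\uu_\Theta\cap\uu^j)/(\uu_\Theta\cap\uu^{j+1})\qquad(j\ge1).
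\]
Thus $A^1_\Theta$ is the direct sum of the images of the $\g_\alpha$ with $\alpha\in\Theta$.

Fix $\alpha\in\Theta$, and let $\m_1$ be the space attached to $\alpha$ in Section~\ref{rankone}. It is a quotient of $\uu_\Delta$. Let $\tilde e\in\uu_\Delta$ lift $e\in\m_1$, and let $\tilde z\in z_{\{\alpha\}}+\uu_{\{\alpha\}}$. Then $[\tilde z,\tilde e]$ lies in $\uu_{\{\alpha\}}\subseteq\uu_\Theta$, and modulo $\uu^2$ it equals the $\g_\alpha$-component of $\tilde e$. So $e\mapsto[\tilde z,\tilde e]$ is a well-defined map from $\m_1$ onto the image of $\g_\alpha$ in $A^1_\Theta$.

Taking isometric lifts over $K_v$ shows that this map has norm at most $c_v\|\bar z_{\{\alpha\}}\|_v$. By Proposition~\ref{descent} and Lemma~\ref{levi}, $A^1_\Theta$ is therefore spanned by vectors of height $\preceq2L^2D$. The same holds for $A^1_\Delta$.

By (b), the image of the bracket $A^1_\Delta\times A^j_\Theta\to A^{j+1}_\Theta$ spans its target. Using \eqref{bracket} and induction, we see that $A^j_\Theta$ is spanned by vectors of height $\preceq2jL^2D$. Hadamard's inequality now gives
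\[
\hgt(\uu_\Theta)=\sum_j\hgt(A^j_\Theta)\preceq2L^2D\sum_jj\dim A^j_\Delta.
\]
The indices $j$ with $A^j_\Delta\ne0$ are consecutive, and the dimensions add up to $n=\dim\uu_\Delta\le(L-1)/2$. The last sum is therefore at most $n(n+1)/2\le L^2/8$.
\end{proof}

The following lemma provides small grading elements outside a given hypersurface.

\begin{lem}\label{generic}
Let $\Theta\ne\emptyset$, and let $f$ be a nonzero polynomial function on the affine space $z_\Theta+\uu_\Theta$, of degree at most a constant depending on $N$ times $M+1$. Then there is $s\in z_\Theta+\uu_\Theta$ with $f(s)\ne0$ and
\[
\hgt(s)\preceq(L^4/4+2)D+C\mu,
\]
where $C$ depends only on $N$.
\end{lem}

\begin{proof}
Put $\rr=Kz_\Theta+\uu_\Theta$. Lemmas~\ref{levi} and~\ref{nilradical} give $\hgt(\rr)\preceq(L^4/4+2)D$. Choose a basis $w_0,\dots,w_n$ of $\rr$ by Lemma~\ref{siegel}, and scale each $w_i\in K^N$ so that one of its coordinates is $1$. Then $\|w_i\|^0_v\ge1$ for all $v$. For $w=\sum\xi_iw_i$ it follows that
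\[
\|w\|^0_v\le c_v\max_i\{1,|\xi_i|_v\}\prod_i\|w_i\|^0_v.
\]
By \eqref{compare}, if $w\neq0$ then
\[
\hgt(w)\preceq h(\xi)+\sum\hgt(w_i)\preceq h(\xi)+\hgt(\rr).
\]

Let $\lambda(w)$ be the coefficient of $z_\Theta$ in $w$, and put $b=\deg f+1$. Then $\lambda(w)^bf(w/\lambda(w))$ is a nonzero form of degree $b$ in $\xi$, and it is divisible by $\lambda(w)$. It does not vanish on all of $E^{n+1}$ if $E\subseteq K$ has more than $b$ elements. We choose $E$ as follows.
\begin{itemize}
\item If $K$ is a number field, take $E=\{0,1,\dots,b\}$.
\item If $k$ is infinite, take $E\subseteq k$.
\item If $k$ is finite, take the polynomials in $k[t]$ of degree at most $\log_2(b+1)$.
\end{itemize}
In each case we find $\xi$ with $h(\xi)\le C\mu$ at which the form does not vanish. Take $s=w/\lambda(w)$.
\end{proof}

\section{Proof of main results}\label{proofs}

In both proofs below, the variety under consideration is geometrically irreducible and is not contained in $\Z$. From each of the sets of forms defining $\Z$, we choose one form that does not vanish identically on it. The product $\Phi$ of these forms has degree at most $M$, vanishes on $\Z$, and does not vanish identically on the variety.

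\begin{proof}[Proof of Theorem~\ref{lie}]
(i) By (a), $\Lie Q$ is $G(K)$-conjugate to some $\p_\Theta$. Lemmas~\ref{levi} and~\ref{nilradical} give
\[
\hgt(\p_\Theta)=\hgt(\uu_\Theta)+\hgt(\p_\Theta/\uu_\Theta)\preceq(L^4/4+1)D\le L^4D.
\]
Now apply \eqref{compare}.

\smallskip
(ii) By (a), $\Lie Q$ is $G(K)$-conjugate to some $\p_\Theta^-$, and $\Theta\ne\emptyset$ because $Q$ is proper. Let $[-\ell,\ell]$ be the interval of degrees for $z_\Theta$. Let $\pi$ be the polynomial of degree at most $2\ell<L$ that equals $1$ at $-\ell,\dots,0$ and vanishes at $1,\dots,\ell$. Its coefficients lie in $\frac1{(2\ell)!}\zed$.

For $s=uz_\Theta$ as in \eqref{conj}, the operator $\pi(\ad s)$ is the projection of $\g$ onto $\q(s)=u\p_\Theta^-$ with kernel $\uu_\Theta$. If $y_1,\dots,y_n$ is a fixed basis of $\p^-_\Theta$, then
\[
\omega(s)=\pi(\ad s)y_1\wedge\dots\wedge\pi(\ad s)y_n
\]
is a nonzero Pl\"ucker vector of $\q(s)$. It is a polynomial in $s$ of degree at most $L^2$.

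The same description holds for $s=uz_\Theta$ with $u\in U_\Theta(\overline K)$. By the density in (a), the polynomial $f(s)=\Phi(\omega(s))$ is therefore nonzero, and its degree is at most $L^2M$. Choose $s$ by Lemma~\ref{generic}. Then $\q(s)\notin\Z$.

Since $\|s\|_v\ge c_v^{-1}$, the bijection $\g/\uu_\Theta\to\q(s)$ induced by $\pi(\ad s)$ has norm at most $c_v\|s\|_v^{L}$. Using \eqref{det}, together with $\hgt(\uu_\Theta)\ge0$ and $\hgt(s)\ge0$, we find
\[
\hgt(\q(s))\preceq D+L^2\hgt(s)\preceq(1+L^6/4+2L^2)D+CL^2\mu.
\]
The coefficient of $D$ is at most $L^6$, because $L\ge3$.

\smallskip
(iii) Apply Lemma~\ref{generic} with $\Theta=\Delta$ and $f=1$. For $|j|\le\ell$ put $V_j=\ker(\ad s-j)$, and put $V_j=0$ for the other integers $j$. By \eqref{conj}, this is a grading of the required kind. The operator $\ad s-j$ maps $\g/V_j$ bijectively onto a subspace of $\g$, with norm at most $c_v\|s\|_v$. That subspace has nonnegative height, so
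\[
0\preceq D-\hgt(V_j)+L\hgt(s).
\]
Finally, $1+L(L^4/4+2)\le L^5$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $G\subseteq\mathrm{PGL}_N$ be the identity component of the stabilizer of $X$. It is defined over $K$ and acts transitively on $X$. It also acts faithfully, since $X$ is irreducible and lies in no hyperplane. The radical and the center of $G$ are contained in every parabolic subgroup, so they act trivially on $X$. Hence $G$ is semisimple and adjoint.

We regard $\g=\Lie G$ as a subspace of $\mathfrak{sl}_N\subseteq K^{N^2}$, and take $F$ to be the commutator. Then $H(F)=1$, $L<N^2$ and $D=\log\HH(\g)$.

Since $X$ is cut out by $I_X$, we have $\g=\{y\in\mathfrak{sl}_N:yI_X\subseteq I_X\}$. If $\omega$ is a Pl\"ucker vector of $I_X$, the condition on $y$ says that $y\omega$ is proportional to $\omega$. So $\g$ is defined by at most $N^2$ independent linear equations, chosen among the trace and the $2\times2$ minors of the pair $(\omega,y\omega)$. The coefficients of these minors are quadratic forms in $\omega$ with bounded integer coefficients. A subspace and its annihilator have the same height, so Hadamard's inequality gives
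\begin{equation}\label{DI}
D\preceq2N^2\log\HH(I_X).
\end{equation}

The stabilizer of a point of $X(K)$ is a proper parabolic $K$-subgroup. By (a), there is a point of $X(K)$, represented by $x_0\in K^N$, whose stabilizer has Lie algebra $\p_\Theta^-$ with $\Theta\ne\emptyset$. As $X$ spans $\pee^{N-1}$, the vector $x_0$ generates $K^N$ as a $\g$-module. It therefore also generates $K^N$ as a $\uu_\Theta$-module.

Write $z_\Theta x_0=\theta x_0$. Then $z_\Theta$ is diagonalizable on $K^N$. Its $\theta$-eigenspace is $Kx_0$, and the sum of its other eigenspaces is $\uu_\Theta K^N$. The generators $\g_\alpha$ of $\uu_\Delta$ raise eigenvalues by $0$ or $1$, so all eigenvalues lie among $\theta,\theta+1,\dots,\theta+N-1$. Since the trace is zero, $N\theta$ is an integer and $|\theta|\le N$.

For $s=uz_\Theta$ as in \eqref{conj}, put
\[
B(s)=\prod_{j=1}^{N-1}(s-\theta-j).
\]
This matrix has rank one. Its image is the line $ux_0$, which is a point of $X(K)$, and its kernel is $\uu_\Theta K^N$. In particular, $B(s)x_0$ is nonzero and represents $ux_0$. The same is true for $u\in U_\Theta(\overline K)$. So $f(s)=\Phi(B(s)x_0)$ is a nonzero polynomial of degree at most $NM$.

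Choose $s$ by Lemma~\ref{generic}, and let $x$ be a nonzero column of $B(s)$. Then $x\in X(K)\setminus\Z$. Since $\|s\|_v\ge c_v^{-1}$, the entries of $B(s)$ are at most $c_v\|s\|_v^N$. By \eqref{DI},
\[
\log H(x)\preceq N\hgt(s)\preceq2N^3\bigl(N^8/4+2\bigr)\log\HH(I_X)+CN\mu.
\]
For $N\ge2$ the coefficient of $\log\HH(I_X)$ is at most $N^{11}$. This gives $x_1$.

Once $x_1,\dots,x_i$ have been found with $i<N$, we add to $\Z$ a hyperplane containing them and repeat the argument. Each such step is carried out with $M+1$ in place of $M$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{degree}]
Here $\sigma=\mu=0$, so the implied constant in Theorem~\ref{main} is $1$, whatever $\Z$ may be. Hadamard's inequality gives $\log\HH(I_X)\le\sum\deg_tQ_i$. If the coordinates of $x$ are coprime polynomials, then $\log H(x)$ is their largest degree. So the points in question lie in no proper closed subset of $X$.
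\end{proof}

\appendix
\section{Siegel's lemma over an arbitrary field of constants}\label{app}

The following is a standard consequence of the Riemann--Roch theorem. We include a proof because $k$ may be infinite or imperfect.

\begin{thm}
Let $K$ be a function field, and let $W$ be an adelic space of dimension $n$. Then $W$ has a basis with $\sum\hgt(w_i)\le\hgt(W)+n\sigma$.
\end{thm}

\begin{proof}
Let $Y$ be the regular projective curve over $k$ with function field $K$, and let $\phi\colon Y\to\pee^1$ be the finite map of degree $d$ given by $t$. The unit balls of $W$ define a vector bundle $\mathcal E$ on $Y$ of degree $-d\hgt(W)$. Write
\[
\phi_*\mathcal E=\bigoplus_{j=1}^{nd}\mathcal O(b_j),\qquad b_1\ge b_2\ge\dots\ge b_{nd}.
\]
The $j$th summand gives a nonzero map $\phi^*\mathcal O(b_j)\to\mathcal E$, and hence a vector in $W$ of height at most $-b_j$. These vectors are linearly independent over $k(t)$, so the first $(i-1)d+1$ of them span a $K$-space of dimension at least $i$. We can therefore choose a basis among them with $\hgt(w_i)\le-b_{(i-1)d+1}$. It follows that $\sum_i\hgt(w_i)\le-d^{-1}\sum_jb_j$. By Riemann--Roch,
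\[
\sum_j(b_j+1)=\chi(\mathcal E)=-d\hgt(W)+n(1-g),
\]
and the result follows.
\end{proof}

\end{document}
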